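# Cheeger Inequalities and the Approximability of Synchronization over Compact Lie Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Synchronization over a compact Lie group asks for $n$ group elements that best fit, in the least squares sense, given measurements of some of their ratios. We show that the worst-case difficulty of this problem is governed by the topology of the group. We prove a Cheeger-type inequality, valid on every graph, that bounds the optimal frustration in terms of a corrected eigenvalue $\lambda$ of the Connection Laplacian. The bound has order $\sqrt\lambda$ for disconnected groups, $\lambda$ for simply connected groups, and $\lambda\log(1/\lambda)$ for all other groups, and each order is optimal. The proof gives an $O(\log n)$-approximation algorithm for every group and a constant-factor approximation for simply connected ones. We also prove that approximation within $c\log n$ is NP-hard whenever the fundamental group is nontrivial. In particular, the approximation threshold of $O(d)$ and $SO(d)$ synchronization is $\Theta(\log n)$ for every $d\ge2$.

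**Keywords:** Group Synchronization, Cheeger Inequality, Connection Laplacian, Hardness of Approximation, Fundamental Group.

## 1. Introduction

Suppose that many cameras photograph one scene, and that for some pairs of cameras we can estimate the rotation taking one to the other. Because of errors, the product of the estimates around a cycle is rarely the identity, so no choice of orientations fits them all. We would like to find orientations that fit almost as well as the best ones, whatever the errors are and whichever pairs were measured.

Formally, let $\mathcal G$ be a compact Lie group, realized as a closed subgroup of $O(d)$. An instance is a weighted graph $G=(V,E)$ on $n$ vertices, with a measurement $\rho_{ij}=\rho_{ji}^{-1}\in\mathcal G$ on each edge. We seek a *potential* $g:V\to\mathcal G$ of minimum *frustration*, the normalized mean of $\|g_i-\rho_{ij}g_j\|_F^2$ over the edges. For $O(1)$ this is Min-UnCut. For $SO(2)$ it is angular synchronization [Si], and for $SO(3)$ it is rotation averaging [EOKC].

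Bandeira, Singer and Spielman [BSS] gave a worst-case guarantee for $O(d)$, in the form of a Cheeger inequality for the Connection Laplacian. It is informative when $G$ has a large spectral gap. Much later work shows that relaxations or local methods are exact when the noise is small compared with the connectivity (see, e.g., [BBS, EOKC, Li]). Bandeira, Kennedy and Singer [BKS] approximate the complementary maximization problem within a constant factor on all graphs, but this does not give small frustration when the optimum is small. For $O(1)$, Goemans and Williamson [GW] find frustration $O(\sqrt\varepsilon)$ when the optimum is $\varepsilon$, and an $O(\sqrt{\log n})$-approximation is known [ACMM]. For the circle, exact optimization is NP-hard [ZH], and related maximization problems are hard within particular constants [BRS]. To our knowledge, no super-constant hardness was known for any connected group.

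This paper has three main theorems. Theorem 2.2 is a Cheeger inequality for $SO(d)$ and $O(d)$ that involves no spectral gap and has absolute constants. Theorem 2.4 gives such an inequality, and an approximation algorithm, for every compact Lie group. Theorem 2.5 gives matching NP-hardness. The resulting picture is as follows.

| Topology of $\mathcal G$ | Examples ($d\ge2$) | Achievable frustration when the optimum is $\varepsilon$ | Approximation ratio |
|---|---|---|---|
| connected and simply connected | $SU(d)$, $Sp(d)$ | $\Theta(\varepsilon)$ | $O(1)$ |
| connected, $\pi_1\neq0$ | $SO(d)$, $U(d)$ | $\Theta(\varepsilon\log\frac1\varepsilon)$ | $\Theta(\log n)$ |
| disconnected | $O(d)$ | $\Theta(\sqrt\varepsilon)$ | $O(\log n)$, tight if $\pi_1\ne0$ |

Only the hardness of beating $\sqrt\varepsilon$ in the last row uses the Unique Games Conjecture. Note that $SO(3)$ and its double cover $SU(2)$ fall in different rows.

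Several ideas come from earlier work. Gaussian projection followed by polar decomposition is the rounding of [BKS], and for spheres the three rates can be read off from the formulas in [BOV]. Our rounding for general groups is an equivariant version of the randomly translated singular projection of Federer and Fleming [FF] and Hardt and Lin [HL]. The logarithmic cost of a vortex is classical in Ginzburg–Landau theory [Sa, Je]. Encodings of linear equations by cell complexes appear in [CF, GTF].

The remainder of this section sets up the problem. Section 2 presents the algorithms and theorems, and Section 3 proves them. Section 4 treats hardness for disconnected groups. Section 5 shows that the inequalities are tight, and Section 6 lists open problems.

### 1.1 Notation

Matrix norms are Frobenius norms unless marked otherwise. Edge weights are $w_{ij}$, degrees are $d_i=\sum_jw_{ij}>0$, and $\operatorname{vol}(G)=\sum_id_i$. The average over edges is
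$$\langle a_{ij}\rangle=\frac1{\operatorname{vol}(G)}\sum_{i,j}w_{ij}a_{ij}.$$
We write $\mathcal G_0$ for the identity component of $\mathcal G$. "Simply connected" includes connected. The letters $c,C$ denote positive constants that may change from line to line. They may depend on $\mathcal G$ unless we call them absolute.

Algorithms are randomized and use real arithmetic, with finitely many constants depending on $\mathcal G$ built in. Their success probability can be increased by repetition. Semidefinite programs can be solved to additive error $\zeta$ in time polynomial in their size and $\log(1/\zeta)$, and we suppress this error.

Our constructions may create loops and parallel edges. To remove them, replace every edge by a path of three edges of the same weight, one carrying the measurement and two carrying $I$. This multiplies the optimal frustration by a factor between $1/9$ and $1/3$.

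### 1.2 Frustration and the Connection Laplacian

Following [BSS], put
$$\nu(g)=\frac1{2d}\big\langle\|g_i-\rho_{ij}g_j\|^2\big\rangle,\qquad \nu_G=\min_{g:V\to\mathcal G}\nu(g).$$
Let $W_1$ be the matrix with blocks $w_{ij}\rho_{ij}$, and let $D_1$ be block diagonal with blocks $d_iI$. The Connection Laplacian is $L_1=D_1-W_1$, and its normalized version is $\mathcal L_1=D_1^{-1/2}L_1D_1^{-1/2}$. If $\mathcal L_0$ denotes the normalized Laplacian of $G$, the main theorem of [BSS] states that, for $\mathcal G=O(d)$,
$$\frac1d\sum_{k=1}^d\lambda_k(\mathcal L_1)\le\nu_G\le\frac{1026\,d^3}{\lambda_2(\mathcal L_0)}\sum_{k=1}^d\lambda_k(\mathcal L_1).$$
An example in [BSS] shows that the dependence on $\lambda_2(\mathcal L_0)$ cannot be dropped. An inequality for all graphs therefore needs a different spectral quantity.

### 1.3 The corrected eigenvalue

We use the correction that Delorme and Poljak [DP] introduced for Max-Cut:
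$$\lambda^*=\max\big\{\lambda_1(\mathcal L_1+\Lambda):\ \Lambda\text{ symmetric and block diagonal},\ \operatorname{tr}(D_1\Lambda)=0\big\}.$$
A *relaxed potential* is a family of matrices $X_i\in\mathbb R^{d\times N}$, for any $N$, with $X_iX_i^T=I$. Define $\nu(X)$ by the same formula as $\nu(g)$. If $Z$ has blocks $X_iX_j^T$, then $\nu(X)=\operatorname{tr}(L_1Z)/(d\operatorname{vol}(G))$. Minimizing this over $Z\succeq0$ with $Z_{ii}=I$ is the standard semidefinite relaxation.

The dual program maximizes $\operatorname{tr}S/(d\operatorname{vol}(G))$ over block diagonal $S\preceq L_1$. Strong duality holds because $Z=I$ is feasible. Substituting $S=D_1(\lambda I-\Lambda)$ gives
$$\lambda^*=\min_X\nu(X)\le\min(\nu_G,1).\tag{1.1}$$
The matrix $D_1^{1/2}ZD_1^{1/2}/\operatorname{vol}(G)$ has trace $d$ and eigenvalues in $[0,1]$. Hence $\lambda^*\ge\frac1d\sum_{k\le d}\lambda_k(\mathcal L_1)$, so $\lambda^*$ is at least the lower bound of [BSS].

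We will use the following path several times. If $XX^T=X'X'^T=I$, then
$$X(\alpha)=\Big[\ \tfrac{X+X'}2+\cos\alpha\,\tfrac{X-X'}2\ \Big|\ \sin\alpha\,\tfrac{X-X'}2\ \Big],\qquad0\le\alpha\le\pi,\tag{1.2}$$
has orthonormal rows. It joins $[X\,|\,0]$ to $[X'\,|\,0]$ at constant speed $\|X-X'\|/2$.

## 2. Cheeger-type inequalities and approximation thresholds

Here we state the results and outline the ideas behind them. The proofs are in Section 3.

### 2.1 Synchronization in $SO(d)$ and $O(d)$

Let $d\ge2$. The polar factor of a square matrix is discontinuous on a hypersurface. That of a $d\times(d-1)$ matrix is discontinuous only in codimension two. We therefore round $d-1$ columns and let the determinant choose the last one. The idea of using $d-1$ columns for $SO(d)$ was suggested in [BSS].

**Algorithm 2.1.** *Compute an optimal relaxed potential $X$ and choose signs $\xi_i\in\{\pm1\}$. Draw a standard Gaussian matrix $R\in\mathbb R^{N\times(d-1)}$. Put $A_i=X_iR$ and $U(A_i)=A_i(A_i^TA_i)^{-1/2}$. Output the orthogonal matrices $g_i=[\,U(A_i)\,|\,u_i\,]$, with the last column chosen so that $\det g_i=\xi_i$.*

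For $SO(d)$ all the signs are $+1$. For $O(d)$ they are an approximate solution of the $O(1)$ problem with measurements $\det\rho_{ij}$, chosen as in Section 3.1. Lemma 3.3 bounds the frustration of the output, and leads to the following result.

**Theorem 2.2.** *There is an absolute constant $C$ such that, on every weighted graph,*
$$\lambda^*\le\nu_G\le C\lambda^*\log\frac e{\lambda^*}\qquad\text{for }\mathcal G=SO(d),$$
$$\lambda^*\le\nu_G\le\sqrt{\frac{2\lambda^*}d}+C\lambda^*\log\frac e{\lambda^*}\qquad\text{for }\mathcal G=O(d).$$
*Algorithm 2.1 attains these bounds in expectation. For both groups, a potential with $\nu(g)\le C\log(nd)\,\nu_G$ can be found in randomized polynomial time.*

### 2.2 Synchronization in an arbitrary compact Lie group

Define an integer $\kappa$ and an increasing function $\varphi_{\mathcal G}$ on $[0,1]$ by
$$(\kappa,\varphi_{\mathcal G}(t))=\begin{cases}(1,\ \sqrt t)&\text{if $\mathcal G$ is disconnected,}\\(2,\ t\log(e/t))&\text{if $\mathcal G$ is connected but not simply connected,}\\(3,\ t)&\text{if $\mathcal G$ is simply connected.}\end{cases}$$

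A Gaussian projection takes us, at the cost of a constant factor, to the fixed manifold
$$\mathcal S=\{Y\in\mathbb R^{d\times(d+4)}:YY^T=I\}.$$
We then need a map $\mathcal S\to\mathcal G$ that commutes with left multiplication by $\mathcal G$. This amounts to choosing a point in every orbit, which in general cannot be done continuously. We will do it continuously outside a random set of codimension $\kappa$. Such a set passes within distance $t$ of a given point with probability $O(t^\kappa)$, and this produces the three rates.

The algorithm uses four maps. Lemma 3.5 provides polynomial maps $q:\mathcal S\to\mathbb R^M$ and $s:\mathbb R^M\to\mathbb R^{d\times(d+4)}$, which depend only on $\mathcal G$. The first records the orbit of a point, and the second returns an approximate representative of the orbit. The map $P$, given by (3.3), retracts almost all of $\mathbb R^M$ onto the $(\kappa-1)$-skeleton of the integer grid. Finally, $\Pi$ is the nearest-point projection onto $\mathcal G$.

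**Algorithm 2.3.** *Compute an optimal relaxed potential $X$. Draw a standard Gaussian matrix $R\in\mathbb R^{N\times(d+4)}$ and an independent uniform vector $a\in[0,1]^M$. Put $A_i=X_iR$ and $Y_i=(A_iA_i^T)^{-1/2}A_i$. Output*
$$g_i=\Pi\Big(Y_i\;s\big(P(q(Y_i)+a)\big)^T\Big).$$

Lemmas 3.7 and 3.8 analyze this algorithm. Together with (1.1), they give the general Cheeger inequality.

**Theorem 2.4.** *For every compact Lie group $\mathcal G\subset O(d)$ there is a constant $C$ such that, on every weighted graph,*
$$\lambda^*\le\nu_G\le C\,\varphi_{\mathcal G}(\lambda^*).$$
*Algorithm 2.3 attains the upper bound in expectation. In particular, it is a constant-factor approximation when $\mathcal G$ is simply connected. For every $\mathcal G$, a potential with $\nu(g)\le C\log n\cdot\nu_G$ can be found in randomized polynomial time.*

### 2.3 The limits of efficient synchronization

When $\pi_1(\mathcal G_0)\neq0$, a potential has a winding class along each cycle of the graph, and we can treat this class as a variable. Gluing an $L\times L$ grid along several cycles imposes a linear equation on their classes. A satisfied equation can be filled in at bounded cost. A violated equation forces a vortex, which costs order $\log L$. It is hard to tell almost satisfiable linear systems from those that are far from satisfiable, so we obtain a gap of order $\log L$, where $L$ may be polynomially large.

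**Theorem 2.5.** *Suppose that $\pi_1(\mathcal G_0)\ne0$. There is a constant $c>0$ such that the following problems are NP-hard:*

*(a) approximating $\nu_G$ within a factor $c\log n$;*

*(b) for each sufficiently small fixed $\varepsilon>0$, distinguishing $\nu_G\le\varepsilon$ from $\nu_G\ge c\,\varepsilon\log(1/\varepsilon)$.*

*For $O(d)$ and $SO(d)$ with $d\ge2$, the constant $c$ is absolute.*

Thus, unless $\mathrm{NP}\subseteq\mathrm{BPP}$, the best approximation ratio for each of these groups is $\Theta(\log n)$. In view of [ACMM], $O(2)$ synchronization is then strictly harder to approximate than $O(1)$ synchronization.

## 3. Proof of the main results

### 3.1 Proofs for synchronization in $SO(d)$ and $O(d)$

All constants in this subsection are absolute. We begin with the small singular values of a Gaussian matrix.

**Lemma 3.1.** *Let $A$ be a standard Gaussian $d\times(d-1)$ matrix with singular values $\sigma_1\le\dots\le\sigma_{d-1}$. Let $0<\tau\le1$ and $t=\tau\sqrt d$. Then*
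$$\mathbb P(\sigma_1<t)\le4d^2\tau^2,\qquad\mathbb E\,\#\{k:\sigma_k<t\}\le Cd\tau,\qquad\mathbb E\sum_k\frac k{\max(\sigma_k,t)^2}\le Cd\log\frac e\tau.$$

*Proof.* For $\sigma_1$ we use the argument of [SST]. Let $v$ be an independent standard Gaussian vector. The variable $v^T(A^TA)^{-1}v$ is distributed as $\|v\|^2/\chi^2_2$, with independent numerator and denominator. It therefore exceeds $1/(4u^2)$ with probability at most $2du^2$. It is also at least $\sigma_1^{-2}$ times the square of an independent standard normal variable, and that square exceeds $1/4$ with probability at least $1/2$. Hence
$$\mathbb P(\sigma_1\le u)\le4du^2\qquad\text{for all }u>0.\tag{3.1}$$

For $k\ge2$, put $j=\lfloor k/2\rfloor$ and $l=\lceil k/2\rceil$, and delete $j$ columns of $A$ to obtain $A'$. By interlacing, $\sigma_k(A)\ge\sigma_l(A')$. The mean of an inverse Wishart matrix gives $\mathbb E\operatorname{tr}(A'^TA')^{-1}=(d-1-j)/j$. So
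$$\mathbb E\,\sigma_k^{-2}\le\frac d{jl}\le\frac{5d}{k^2}.\tag{3.2}$$

The first claim is (3.1). The second follows by summing $\mathbb P(\sigma_k<t)\le\min(1,5d^2\tau^2/k^2)$ over $k$. In the third, the term $k=1$ is at most
$$\int_0^{t^{-2}}\min(1,4d/u)\,du\le Cd\log(e/\tau).$$
The terms with $2\le k\le d\tau$ contribute at most $\sum_{k\le d\tau}k/t^2\le d$. By (3.2), the remaining terms contribute at most $\sum_{d\tau<k\le d}5d/k\le5d\log(e/\tau)$. $\square$

Next we smooth the polar factor. Let $f(x)=\sin(\pi x/2t)$ for $|x|\le t$, and $f(x)=\operatorname{sign}x$ otherwise. Let $F(A)$ be obtained by applying $f$ to the singular values of $A$. Then $F(OAO')=OF(A)O'$ for orthogonal $O,O'$, and
$$\|F(A)-U(A)\|^2\le\#\{k:\sigma_k<t\}.$$

**Lemma 3.2.** *If $XX^T=X'X'^T=I$ and $R$ is as in Algorithm 2.1, then*
$$\mathbb E\|F(XR)-F(X'R)\|^2\le C\log(e/\tau)\,\|X-X'\|^2.$$

*Proof.* The divided differences of $f$, with $f[x,x]=f'(x)$, satisfy
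$$|f[x,y]|\le\frac4{\max(|x|,|y|,t)}.$$
If $\max(|x|,|y|)\le2t$, this follows from $|f'|\le\pi/2t$. Otherwise, either $f(x)=f(y)$ or $|x-y|\ge\max(|x|,|y|)/2$.

Let $A$ have full rank. The matrix $\hat A=\begin{pmatrix}0&A\\A^T&0\end{pmatrix}$ has eigenvalues $\pm\sigma_k$ and $0$, and $f(\hat A)=\widehat{F(A)}$. In an eigenbasis of $\hat A$, the derivative of the matrix function $f$ multiplies the $(x,y)$ entry by $f[x,y]$ (the Daleckii–Krein formula [Bh, Theorem V.3.3]). The $(0,0)$ entry of every perturbation $\hat E$ vanishes, because the kernel of $\hat A$ lies in the first summand. There are $8k$ ordered pairs of eigenvalues whose larger index is $k$. So the linear map $DF(A)$ has squared Hilbert–Schmidt norm at most $128\sum_kk/\max(\sigma_k,t)^2$.

For Gaussian $A$, the quadratic form $E\mapsto\mathbb E\|DF(A)[E]\|^2$ is invariant under $E\mapsto OEO'$. It is therefore a multiple of $\|E\|^2$, and Lemma 3.1 bounds its trace. This gives
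$$\mathbb E\|DF(A)[E]\|^2\le\frac{C\log(e/\tau)}{d-1}\|E\|^2.$$

Now follow the path (1.2), adding independent Gaussian rows to $R$. At a given $\alpha$, write $\dot X=\Omega X(\alpha)+H$, where $\Omega=\dot XX(\alpha)^T$. Then $\Omega$ is skew-symmetric, $HX(\alpha)^T=0$, and $\|\dot X\|^2=\|\Omega\|^2+\|H\|^2$. The matrix $A=X(\alpha)R$ is standard Gaussian and independent of $HR$. By equivariance of $F$,
$$\frac d{d\alpha}F(X(\alpha)R)=\Omega F(A)+DF(A)[HR].$$
The first term has norm at most $\|\Omega\|$. Since $\mathbb E\|HR\|^2=(d-1)\|H\|^2$, the second has mean square at most $C\log(e/\tau)\|H\|^2$. Integrating over $\alpha$ and applying Cauchy–Schwarz finishes the proof. $\square$

We can now bound the effect of the whole rounding step.

**Lemma 3.3.** *Let $\nu(X)\le\varepsilon$ with $0<\varepsilon\le1$. Let $\beta$ be the weighted fraction of edges with $\xi_i\neq\xi_j\det\rho_{ij}$. The output of Algorithm 2.1 satisfies*
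$$\mathbb E\,\nu(g)\le C\varepsilon\log(e/\varepsilon)+2\beta/d.$$
*With probability at least $1/2$, it satisfies $\nu(g)\le C\log(nd)\,\nu(X)+2\beta/d$.*

*Proof.* If $h\in SO(d)$, the nonzero singular values of $I-h$ come in equal pairs. So the last column carries at most half of $\|I-h\|^2$. Applying this to $h=g_i^T\rho_{ij}g_j$ shows that, on an edge whose signs agree,
$$\|g_i-\rho_{ij}g_j\|^2\le2\|U(A_i)-\rho_{ij}U(A_j)\|^2.$$
On any other edge the last column contributes at most $4$. Thus
$$\nu(g)\le\frac1d\big\langle\|U(A_i)-\rho_{ij}U(A_j)\|^2\big\rangle+\frac{2\beta}d.$$
Replace $U$ by $F$, and apply Lemma 3.2 to $X_i$ and $\rho_{ij}X_j$. By Lemma 3.1, the first term has expectation at most $C\tau+C\log(e/\tau)\nu(X)$. The choice $\tau=\varepsilon$ gives the first claim.

For the second, take $\tau=1/(4d\sqrt n)$. With probability at least $3/4$ we have $F(A_i)=U(A_i)$ for all $i$. By Markov's inequality, with probability at least $3/4$ the first term, with $F$ in place of $U$, is at most $C\log(e/\tau)\nu(X)$. $\square$

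*Proof of Theorem 2.2.* For $SO(d)$ we have $\beta=0$, so Lemma 3.3 and (1.1) suffice. For $O(d)$ it remains to choose the signs.

For the inequality, we use the rounding of [GW]. Let $\xi$ be the signs of a centered Gaussian vector with covariance $\det(X_iX_j^T)$. This matrix has unit diagonal and is positive semidefinite by Cauchy–Binet.

Every $d\times d$ contraction $B$ satisfies $\det B\ge\operatorname{tr}B-(d-1)$. This is clear for orthogonal matrices. The general case follows by replacing the singular values of $B$ with independent random signs of the same means and taking expectations. With $\Delta=\|X_i-\rho_{ij}X_j\|$, we obtain
$$\det(X_iX_j^T)\det\rho_{ij}\ge1-\Delta^2/2.$$
For $\Delta\le2$, the signs therefore disagree on this edge with probability at most $\frac1\pi\arccos(1-\Delta^2/2)\le\Delta/2$. The bound $\Delta/2$ is trivial for larger $\Delta$. By Cauchy–Schwarz, $\mathbb E\beta\le\frac12\sqrt{2d\lambda^*}$, as required.

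For the approximation ratio, note that orthogonal matrices of opposite determinant are at distance at least $2$. So some choice of signs has $2\beta/d\le\nu_G$. The Min-UnCut algorithm of [ACMM] finds signs whose $\beta$ is within a factor $O(\sqrt{\log n})$ of the minimum. We conclude with the second part of Lemma 3.3. $\square$

### 3.2 Proofs for an arbitrary compact Lie group

The first step of Algorithm 2.3 loses only a constant factor.

**Lemma 3.4.** *For every edge, $\mathbb E\|Y_i-\rho_{ij}Y_j\|^2\le C\|X_i-\rho_{ij}X_j\|^2$.*

*Proof.* Put $A=A_i$, $A'=\rho_{ij}A_j$, $Y=Y_i$ and $Y'=\rho_{ij}Y_j$. Then $A=TY$ and $A'=T'Y'$ with $T,T'$ positive definite, and
$$\operatorname{tr}\big((A-A')(Y-Y')^T\big)=\tfrac12\operatorname{tr}\big((T+T')(Y-Y')(Y-Y')^T\big).$$
It follows that $\|Y-Y'\|\le2\|A-A'\|/\sigma_{\min}(A)$. Each diagonal entry of $(AA^T)^{-1}$ is distributed as $1/\chi^2_5$, so $\mathbb E\,\sigma_{\min}(A)^{-4}<\infty$. Also $\mathbb E\|A-A'\|^4\le C\|X_i-\rho_{ij}X_j\|^4$. Apply Cauchy–Schwarz. $\square$

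Fix $\delta>0$ so small that $\Pi$ is well defined and Lipschitz on the closed $\delta$-neighborhood of $\mathcal G$. On that set, $\Pi(hB)=h\Pi(B)$ for $h\in\mathcal G$. Let $\Sigma\subset\mathbb R^M$ be the set of points with at most $\kappa-1$ non-integer coordinates. The topology of the group enters through the next lemma.

**Lemma 3.5.** *There are an integer $M\ge3$, a $\mathcal G$-invariant polynomial map $q:\mathcal S\to\mathbb R^M$, and a polynomial map $s:\mathbb R^M\to\mathbb R^{d\times(d+4)}$ such that*
$$\operatorname{dist}\big(Ys(z)^T,\mathcal G\big)\le\delta$$
*whenever $Y\in\mathcal S$, $z\in\Sigma$ and $\|z-q(Y)\|_\infty\le2$.*

*Proof.* The group acts freely on $\mathcal S$ by left multiplication. So $\mathcal S\to\mathcal S/\mathcal G$ is a principal bundle over a compact manifold. The invariant polynomials of a compact group are finitely generated and separate orbits. A list of generators, padded with zeros if necessary, gives a map $q_0:\mathcal S\to\mathbb R^M$ that identifies $\mathcal S/\mathcal G$ homeomorphically with $\mathcal B=q_0(\mathcal S)$. Since $\mathcal B$ is compact and locally contractible, some neighborhood of it has a continuous retraction $\theta$ onto $\mathcal B$ [Hat, Theorem A.7].

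By compactness, every small enough $\eta>0$ has two properties.

1. The map $\theta$ is defined at all points within $\ell_\infty$ distance $3\eta$ of $\mathcal B$.
2. If $Y,Z\in\mathcal S$, $\|y-q_0(Y)\|_\infty\le2\eta$ and $q_0(Z)=\theta(y)$, then $\|Y-hZ\|\le\delta/2$ for some $h\in\mathcal G$.

Put $q=q_0/\eta$. Let $K$ be the finite complex formed by the closed faces of $\Sigma$ that come within $\ell_\infty$ distance $2$ of $q(\mathcal S)$.

We construct a continuous map $s_0:K\to\mathcal S$ with $q_0(s_0(z))=\theta(\eta z)$, one dimension at a time. At vertices choose any lift. Over a face of dimension $j\ge1$ the pulled-back bundle is trivial. Extending the lift from the boundary of that face thus amounts to extending a map $\mathbb S^{j-1}\to\mathcal G$ to the ball. If $j=1$, then $\kappa\ge2$ and $\mathcal G$ is connected. If $j=2$, then $\kappa=3$ and $\mathcal G$ is simply connected. In both cases the extension exists.

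Let $s$ be a polynomial map within $\delta/2$ of $s_0$ on $K$. Given $Y$ and $z$ as in the statement, apply property 2 with $y=\eta z$ and $Z=s_0(z)$. We get
$$\|Ys(z)^T-h\|\le\|Y(s(z)-Z)^T\|+\|(Y-hZ)Z^T\|\le\delta.\qquad\square$$

To define the retraction onto $\Sigma$, write $x_l=c_l+u_l$ with $c_l\in\mathbb Z+\frac12$ and $|u_l|\le\frac12$. Let $\omega(x)$ be the $\kappa$-th smallest of $|u_1|,\dots,|u_M|$. When $\omega(x)>0$, set
$$P(x)_l=c_l+\frac{u_l}{2\max(|u_l|,\omega(x))}.\tag{3.3}$$
If $x_l$ is an integer, both choices of $c_l$ give $P(x)_l=x_l$. So $P$ is well defined and continuous on $\{\omega>0\}$.

**Lemma 3.6.** *If $\omega(x),\omega(x')>0$, then $P(x)\in\Sigma$, $\|P(x)-x\|_\infty\le1$, and*
$$\|P(x)-P(x')\|\le C\|x-x'\|/\omega(x).$$
*For any $x$, and $a$ uniform in $[0,1]^M$, we have $\mathbb P(\omega(x+a)<t)\le Ct^\kappa$.*

*Proof.* The coordinate $P(x)_l$ is an integer unless $|u_l|<\omega(x)$, and this happens for at most $\kappa-1$ indices. Also, $P(x)$ lies in the same closed unit cube as $x$.

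The function $\omega$ is $1$-Lipschitz, so the local Lipschitz constant of $P$ is at most $C/\omega$. If $\|x-x'\|\le\omega(x)/2$, integrate this bound along the segment. Otherwise use $\|P(x)-P(x')\|\le\|x-x'\|+2\sqrt M$.

At the point $x+a$, the numbers $|u_l|$ are independent and uniform in $[0,\frac12]$. The last probability is therefore at most $\binom M\kappa(2t)^\kappa$. $\square$

**Lemma 3.7.** *Apply the rounding of Algorithm 2.3 to any relaxed potential $X$. If $\nu(X)\le\varepsilon$ with $0<\varepsilon\le1$, then $\mathbb E\,\nu(g)\le C\varphi_{\mathcal G}(\varepsilon)$. If $\mathcal G$ is connected, then with probability at least $1/2$ we have $\nu(g)\le C\log n\cdot\nu(X)$, whatever the value of $\nu(X)$.*

*Proof.* Put $\Phi(Y)=\Pi\big(Ys(P(q(Y)+a))^T\big)$. By Lemmas 3.5 and 3.6, this is defined whenever $\omega(q(Y)+a)>0$. Since $q$ is invariant, $\Phi(hY)=h\Phi(Y)$ for $h\in\mathcal G$. The maps $q$, $s$ and $\Pi$ are bounded and Lipschitz on the compact sets where they are used. Writing $\omega_i=\omega(q(Y_i)+a)\le\frac12$, we obtain
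$$\|g_i-\rho_{ij}g_j\|=\|\Phi(Y_i)-\Phi(\rho_{ij}Y_j)\|\le C\|Y_i-\rho_{ij}Y_j\|/\omega_i.$$
The left side is also at most $2\sqrt d$. Hence, for $0<\tau\le1$,
$$\nu(g)\le2\big\langle\mathbf 1_{\omega_i<\tau}\big\rangle+C\big\langle\|Y_i-\rho_{ij}Y_j\|^2\,\omega_i^{-2}\,\mathbf 1_{\omega_i\ge\tau}\big\rangle.\tag{3.4}$$
Conditionally on $R$, Lemma 3.6 gives
$$\mathbb E\big[\omega_i^{-2}\mathbf 1_{\omega_i\ge\tau}\big]\le1+C\int_1^{\tau^{-2}}u^{-\kappa/2}\,du\le C\psi(\tau),$$
where $\psi(\tau)$ equals $1/\tau$, $\log(e/\tau)$ or $1$ for $\kappa=1,2,3$ respectively. By Lemma 3.4,
$$\mathbb E\,\nu(g)\le C\tau^\kappa+C\psi(\tau)\,\nu(X).$$
The choice $\tau=\sqrt\varepsilon$ proves the first claim.

If $\kappa\ge2$, take $\tau=c/\sqrt n$ with $c$ small. The first term of (3.4) then vanishes with probability at least $3/4$. By Markov's inequality, the second is at most $C\log n\cdot\nu(X)$ with probability at least $3/4$. $\square$

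For a disconnected group we choose the components first.

**Lemma 3.8.** *For every $\mathcal G$, a potential with $\nu(g)\le C\log n\cdot\nu_G$ can be found in randomized polynomial time.*

*Proof.* The constraints $[g_i]=[\rho_{ij}][g_j]$ in the finite group $\mathcal G/\mathcal G_0$ form a unique game. Distinct components are at positive distance, so some labeling violates at most a $C\nu_G$ fraction of the weight. Gupta and Talwar [GT] give an $O(\log n)$-approximation for the minimum violated weight of a unique game. Run it, and choose $h_i\in\mathcal G$ in the component assigned to $i$. The violated edges contribute at most $C\log n\cdot\nu_G$ to the frustration of any potential, and we discard them.

On the remaining edges, $\rho'_{ij}=h_i^{-1}\rho_{ij}h_j$ lies in $\mathcal G_0$. Let $X$ be an optimal relaxed potential of the original instance, and put $X'_i=h_i^{-1}X_i$. Then $\|X'_i-\rho'_{ij}X'_j\|=\|X_i-\rho_{ij}X_j\|$. Round $X'$ to a $\mathcal G_0$-valued potential $g'$ using Lemma 3.7, and output $g_i=h_ig_i'$. With probability at least $1/2$, the remaining edges contribute at most $C\log n\cdot\lambda^*$. $\square$

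This completes the proof of Theorem 2.4.

### 3.3 Proofs of hardness

Give $\mathcal G_0$ the Riemannian metric induced by the Frobenius norm. Geodesic distance is at most a constant times Frobenius distance. There is also a $\delta_0>0$ such that all loops of length less than $4\delta_0$ are contractible.

For $SO(d)$ the first constant is $\pi/2$, and we may take $\delta_0=1$. Indeed, a loop through $I$ of length less than $4$ contains no matrix with eigenvalue $-1$, so the principal logarithm contracts it.

Let $Q_L$ be the grid graph on $\{0,\dots,L\}^2$, viewed as a union of horizontal and vertical lines. Give the four boundary lines weight $L$ and all other lines weight $1$. Each edge has the weight of its line. For a continuous, piecewise smooth map $f:Q_L\to\mathcal G_0$, let $\mathcal E(f)$ be the weighted sum of $\int|f'|^2$ over the lines.

**Lemma 3.9.** *If the restriction of $f$ to the boundary of the square is not contractible, then $\mathcal E(f)\ge\frac18\delta_0^2\log_2L$.*

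*Proof.* Walk along each line and mark the first points at which the length of the image reaches $0,\ \delta_0/2,\ \delta_0,\ 3\delta_0/2,\dots$. Call an interval between consecutive marks a *piece*. For a piece $J$, let $|J|$ be its length in the grid and $w_J$ the weight of its line. By Cauchy–Schwarz,
$$\mathcal E(f)\ge\frac{\delta_0^2}4\sum_J\frac{w_J}{|J|}.$$

Fix an integer $j$ with $1\le2^j\le L$, and choose a uniformly random residue modulo $2^j$. Keep the boundary lines and all lines whose coordinate has this residue. They cut the square into rectangles with sides of length at most $2^j$.

If every side had an image shorter than $\delta_0$, then the restriction of $f$ to the kept lines would extend over every rectangle. The boundary loop would then be contractible. So some side has an image of length at least $\delta_0$, and it contains a whole piece.

A line of weight $w$ is kept with probability at most $w2^{-j}$. Therefore
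$$1\le\sum_{J:\,|J|\le2^j}w_J2^{-j}.$$
Summing over $j$ gives $\log_2L\le2\sum_Jw_J/|J|$. $\square$

Now suppose $\pi_1(\mathcal G_0)\neq0$. This group is finitely generated and abelian, so it has a surjective homomorphism $\chi$ onto $\mathbb F_p$ for some prime $p$. Every class is represented in a maximal torus, so there is a smooth homomorphism $\gamma:\mathbb R/\mathbb Z\to\mathcal G_0$ with $\chi(\gamma)=1$. For $O(d)$ and $SO(d)$ we take $p=2$ and let $\gamma(t)$ rotate one coordinate plane by $2\pi t$.

For a system of equations with weights $\mu_e$ summing to one, let $\operatorname{unsat}$ denote the least weight violated by any assignment.

**Lemma 3.10.** *Fix $k$. Given a weighted linear system over $\mathbb F_p$ with at most $k$ variables per equation, and a sufficiently large integer $\ell$, one can construct an instance of $\mathcal G$ synchronization with*
$$c\cdot\operatorname{unsat}\cdot\log\ell\ \le\ d\,\ell^2\,\nu_G\ \le\ C\,(1+\operatorname{unsat}\cdot\log\ell).$$
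*The construction takes time polynomial in $\ell$ and the size of the system. For $O(d)$ and $SO(d)$, the constants depend only on $k$.*

*Proof.* We may *pin* vertices to prescribed values, as follows. Introduce a root vertex $o$, and substitute $hg_o$ for the value of any vertex pinned to $h$. An edge at a pinned vertex becomes an edge at $o$ with a suitable measurement. Frustration is invariant under right multiplication, so we may normalize $g_o=I$.

Write the coefficients of each equation $e$ as repeated summands, and add $p$ copies of a new variable $z_e$. This does not change $\operatorname{unsat}$. The equation now reads
$$x_{v_1}+\dots+x_{v_m}=b,\qquad p\le m\le(k+1)p,\quad b\in\{0,\dots,p-1\}.$$
For each variable, including each $z_e$, create a path with $\ell$ edges and pin both ends to $I$. For each equation take a copy of $Q_L$ with $L=m\ell$, with identity measurements and with weights multiplied by $\mu_e$. Attach it as follows.

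- Identify the bottom side with the concatenation of the paths of $v_1,\dots,v_m$.
- Pin the left and right sides to $I$.
- Pin the top vertex $(t,L)$ to $\gamma(bt/L)$.

The total edge weight is $\Theta(\ell^2)$. Call the weighted sum of squared errors on a copy of $Q_L$, before multiplication by $\mu_e$, the *cost* of $e$. Then $d\ell^2\nu(g)$ is comparable to $\sum_e\mu_e\operatorname{cost}(e)$.

*Upper bound.* Take an optimal assignment, with values in $\{0,\dots,p-1\}$. For each satisfied equation, choose the integer $z_e$, with $|z_e|\le kp$, that makes the equation hold over $\mathbb Z$. For the others set $z_e=0$. Put $\gamma(x_vt/\ell)$ at the $t$-th vertex of the path of $v$.

The bottom side of a square then carries $\gamma(\theta(t))$, where $\theta$ is piecewise linear, $\theta(0)=0$ and $|\theta'|\le C/\ell$. If the equation is satisfied, then $\theta(L)=b$, and we assign to $(t,y)$ the value
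$$\gamma\Big(\big(1-\tfrac yL\big)\theta(t)+\tfrac yL\cdot\tfrac{bt}L\Big).$$
This matches all four sides. Every edge has squared error at most $C/\ell^2$, so the cost is at most $C$.

If the equation is violated, extend the boundary values so that they are constant on rays from the center, and put $I$ at the center if it is a vertex. The boundary values are $(C/\ell)$-Lipschitz. So an edge at distance $r$ from the center has squared error at most $C/(1+r)^2$. There are $O(1+r)$ edges at distance between $r$ and $r+1$, and the boundary edges cost $O(1)$ in total. The cost is thus at most $C\log\ell$.

*Lower bound.* Let $g$ be any potential. Multiply each $g_i$ on the right by the inverse of a fixed representative of its component. All measurements lie in $\mathcal G_0$. So an edge whose ends were in the same component keeps its error, and any other edge had error bounded away from zero. The frustration therefore grows by at most a constant factor. For $O(d)$, with a reflection as representative, the factor is at most $4$. We may thus assume that $g$ takes values in $\mathcal G_0$ and that $g_o=I$.

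Join the values at the ends of each edge by a minimizing geodesic of constant speed. Use the same geodesic for all copies of an edge of a variable path. The path of $v$ becomes a loop at $I$, and we define $x_v\in\mathbb F_p$ as the image of its class under $\chi$.

For large $\ell$, the top side of a square is homotopic to $t\mapsto\gamma(bt)$. So $\chi$ sends the boundary loop of the square to $x_{v_1}+\dots+x_{v_m}-b$. By Lemma 3.9, every equation violated by $x$ has cost at least $c\log\ell$. These equations have total weight at least $\operatorname{unsat}$. $\square$

All measurements in this construction are values of $\gamma$ at rational points. Rounding their entries to $O(\log\ell)$ bits changes every $\sqrt{\nu(g)}$ by at most $\ell^{-2}$, so finite precision does not affect the bounds for large $\ell$.

*Proof of Theorem 2.5.* By Proposition A.1, it is NP-hard to distinguish $\operatorname{unsat}\le1/\log N$ from $\operatorname{unsat}\ge c$, for systems of size $N^{O(1)}$ with boundedly many variables per equation. Apply Lemma 3.10 with $\ell\le N$. The two cases become
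$$\nu_G\le\frac{2C}{d\ell^2}\qquad\text{and}\qquad\nu_G\ge\frac{c\log\ell}{d\ell^2}.$$
For (a), take $\ell=N$. Then $n\le N^{O(1)}$, so the gap is at least $c\log n$. For (b), take $\ell=\lceil(2C/(d\varepsilon))^{1/2}\rceil$. Then $\log\ell\ge\frac14\log(1/\varepsilon)$ once $\varepsilon\le d^{-2}$. $\square$

## 4. Hardness for disconnected groups

To complete the table in the introduction, we show that the square root is unavoidable for every disconnected group. The argument is a direct adaptation of that of Khot, Kindler, Mossel and O'Donnell [KKMO].

The Unique Games Conjecture [Kh] states that, for every $\eta>0$, there is an alphabet $[R]$ over which it is NP-hard to distinguish weighted bipartite unique games of value at least $1-\eta$ from those of value at most $\eta$. A proof was recently announced in [OA]. We keep it as an explicit hypothesis.

**Theorem 4.1.** *Assume the Unique Games Conjecture, and let $\mathcal G$ be disconnected. There is a constant $c>0$ such that, for each sufficiently small $\varepsilon>0$, it is NP-hard to distinguish $\nu_G\le6\varepsilon$ from $\nu_G\ge c\sqrt\varepsilon$.*

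*Proof.* Elements of finite order are dense in $\mathcal G$. So there is a finite cyclic subgroup $H$ whose image in $\mathcal G/\mathcal G_0$ has order $r\ge2$. Let $x$ be uniform in $H^R$, and obtain $y$ by resampling each coordinate independently with probability $\varepsilon$.

We use the following form of the Majority Is Stablest theorem [MOO]. There are $c>0$, depending only on $r$, and $\tau,D>0$, independent of $R$, with this property. If $F:H^R\to[0,1]$ has mean $1/r$ and all its degree-$D$ influences are less than $\tau$, then
$$\mathbb E\,F(x)F(y)\le1/r-c\sqrt\varepsilon.$$

Given a unique game, associate with each right vertex $v$ an unknown function $g_v:H^R\to\mathcal G$ satisfying $g_v(hx)=hg_v(x)$ for $h\in H$. Such a function is determined by one value per orbit, and these values are our potential. Sample a left vertex $u$ by weight, and two independent edges $uv,uv'$. Let $\pi,\pi'$ be their bijections to the labels of $u$. Charge
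$$\|g_v(x\circ\pi)-g_{v'}(y\circ\pi')\|^2.$$
This defines an instance with measurements in $H$. If a labeling $a$ has value at least $1-\eta$, then $g_v(x)=x_{a(v)}$ has frustration at most $2(\varepsilon+2\eta)$.

Conversely, let $\mathcal T$ be a union of components of $\mathcal G$, one from each orbit of the left action of $H$ on the components. The function $f_v=\mathbf 1_{\mathcal T}\circ g_v$ has mean $1/r$. Let $F_u(x)$ be the average of $f_v(x\circ\pi)$ over the edges at $u$. Since components are at positive distance,
$$\nu(g)\ge c\,\mathbb P\big(f_v(x\circ\pi)\ne f_{v'}(y\circ\pi')\big)=2c\,\mathbb E_u\big[1/r-\mathbb E\,F_u(x)F_u(y)\big].$$
Each bracket is nonnegative. So $\nu(g)\ge c\sqrt\varepsilon$, unless for at least half of the $u$ the function $F_u$ has a coordinate of degree-$D$ influence at least $\tau$.

In the latter case, label each such $u$ by that coordinate. Label $v$ by a random coordinate of degree-$D$ influence at least $\tau/2$ on $f_v$, if there is one. There are at most $2D/\tau$ such coordinates. By convexity of influences, a $\tau/2$ fraction of the edges at each such $u$ have the matching label on their list. So the game has value at least $\tau^2/(8D)$. It suffices to take $\eta<\min(\varepsilon,\tau^2/(8D))$. $\square$

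Combining this with Theorems 2.4 and 2.5 gives a complete classification.

**Corollary 4.2.** *Assume the Unique Games Conjecture and $\mathrm{NP}\not\subseteq\mathrm{BPP}$. For every compact Lie group, the least frustration that can be guaranteed in polynomial time on instances with $\nu_G\le\varepsilon$ is $\Theta(\varphi_{\mathcal G}(\varepsilon))$ as $\varepsilon\to0$, provided that $\mathcal G$ is nontrivial. A constant-factor approximation exists if and only if $\mathcal G$ is connected and simply connected.*

## 5. Tightness of results

The function $\varphi_{\mathcal G}$ in Theorem 2.4 is optimal for every group, without any complexity assumption. For simply connected groups this is just the inequality $\lambda^*\le\nu_G$.

Let $\mathcal G$ be disconnected. Take a cycle of length $n$ in which one edge carries $h\notin\mathcal G_0$ and the others carry $I$. For any potential, some edge has $g_i$ and $\rho_{ij}g_j$ in different components, so $\nu_G\ge c/n$. Placing the vertices at equal spacing along the path (1.2) from $I$ to $h$ gives
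$$\lambda^*\le\frac{\pi^2\|I-h\|^2}{8dn^2}.$$
Hence $\nu_G\ge c\sqrt{\lambda^*}$. For $O(d)$, with $h$ a reflection, we get $\nu_G\ge2/(dn)\ge\frac2\pi\sqrt{2\lambda^*/d}$. So the dependence on $d$ in Theorem 2.2 is also correct.

Now let $\mathcal G$ be connected with $\pi_1(\mathcal G)\ne0$. Take one grid $Q_L$, pin the top vertex $(t,L)$ to $\gamma(t/L)$, and pin the other three sides to $I$. Lemma 3.9 gives $\nu_G\ge cL^{-2}\log L$. For a relaxed potential, assign to $(t,y)$ the point with parameter $\alpha=\pi y/L$ on the path (1.2) from $I$ to $\gamma(t/L)$. This respects the pinned values and is $(C/L)$-Lipschitz, so $\lambda^*\le CL^{-2}$. Hence
$$\nu_G\ge c\lambda^*\log(e/\lambda^*)\qquad\text{and}\qquad\nu_G\ge c\lambda^*\log n.$$

## 6. Concluding remarks

The relaxation $\lambda^*$ does not depend on which subgroup of $O(d)$ the potential must lie in. Even so, it gives the optimal order of guarantee in terms of $\varepsilon$ for all of them. The hardness results pass to any problem that contains rotation averaging, such as pose-graph optimization with all measured translations equal to zero.

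One case of the dependence on $n$ remains open. If $\mathcal G$ is disconnected and $\mathcal G_0$ is simply connected, the proof of Lemma 3.8 reduces the problem, up to a constant factor, to synchronization over the finite group $\mathcal G/\mathcal G_0$. We do not determine the best ratio in this case, which includes Min-UnCut.

The constant in Theorem 2.4 comes from a compactness argument. It would be interesting to know its optimal growth along families such as $SU(d)$. It would also be useful to attain these guarantees in nearly linear time, and to find the corresponding thresholds for the unsquared frustration considered in [BSS].

## Appendix A. Some technical steps

With a small constant in place of $1/\log N$, the next proposition is due to Håstad [Hå], and that version suffices for Theorem 2.5(b). Harsha, Khot, Lee and Thiruvenkatachari [HKLT] obtain a stronger gap over $\mathbb F_2$, assuming $\mathrm{NP}\not\subseteq\mathrm{BPP}$. We need every prime and a deterministic reduction, so we include a proof. It starts from the reduction of [ABSS], and follows the idea of [HKLT] of carrying out the composition of [ALMSS] with linear tests only.

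**Proposition A.1.** *For every prime $p$ there are $k$ and $c>0$ such that the following problem is NP-hard. Given $N$ in unary and a weighted linear system over $\mathbb F_p$ of size $N^{O(1)}$, with at most $k$ variables per equation, distinguish $\operatorname{unsat}\le1/\log N$ from $\operatorname{unsat}\ge c$.*

We use four known results. Distances between functions are relative Hamming distances.

1. *Projection games* [DS, building on MR]. Such a game is a weighted bipartite graph in which each edge $uv$ carries a partial map $\pi$ from labels of $u$ to labels of $v$. For games of size $N$ with at most $N$ labels, it is NP-hard to distinguish value $1$ from value at most $(\log N)^{-3}$.
2. *The line test* [FS]. Let $q/D$ exceed a suitable absolute constant. Take $f:\mathbb F_q^r\to\mathbb F_q$, and assign a polynomial of degree at most $D$ to each line. Suppose they disagree at a random point of a random line with probability $\delta<0.01$. Then $f$ is within $4\delta$ of a polynomial of total degree at most $D$.
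3. *The linearity test* [BLR]. If $f:\mathbb F_p^B\to\mathbb F_p$ violates $f(y)+f(y')=f(y+y')$ with probability $\delta$, then $f$ is within $C\delta$ of a linear function.
4. *Good codes* [Ju]. Linear codes over $\mathbb F_p$ of constant rate and constant relative distance can be constructed in polynomial time.

The line test also applies to vector-valued $f$. Suppose $\delta<0.01$. For each linear functional $\phi$, the function $\phi\circ f$ is within $4\delta$ of a polynomial $P_\phi$. Since $12\delta+D/q<1$, the Schwartz–Zippel lemma shows that $\phi\mapsto P_\phi$ is linear. So $P_\phi=\phi\circ P$ for a polynomial map $P$. Averaging over $\phi$ shows that $f$ is within $8\delta$ of $P$. In particular, the distance is at most $100\delta$ for every value of $\delta$.

*Proof.* We may assume that $N$ is large. A *block system* has variables in $\mathbb F_p^B$, called blocks, and an explicitly listed distribution on constraints. Each constraint is a list of affine equations involving at most $k$ blocks. We call a transformation *faithful* if it multiplies $\operatorname{unsat}$ by a factor between $c(k,p)>0$ and $1$.

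Any block system can be faithfully changed to have one equation per constraint. To do so, replace each list by the linear combination given by a random coordinate of a good code. We do this after each of the three steps below.

*Step 1: a system with one block.* Start with a projection game, and choose a prime $K\in[\log N,2\log N]$. Use a single block $y=(y_{v,a})$, indexed by vertices and labels. The *basic equations* are
$$\sum_ay_{v,a}=1\quad\text{for each vertex }v,\qquad y_{v,b}=\sum_{a:\pi(a)=b}y_{u,a}\quad\text{for each edge }uv\text{ and label }b.$$
To sample a constraint, choose a random endpoint $v$ of a random edge. Choose also a set $S$ that contains the labels pairwise independently, each with probability $1/K$. Zero sets of random affine functions over $\mathbb F_K$ give a sample space of polynomial size. The constraint consists of all the basic equations, together with $y_{v,a}=0$ for $a\in S$.

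If the game has value $1$, the indicator vector of a satisfying labeling violates the constraint with probability $1/K\le1/\log N$.

Suppose instead that the value is at most $(\log N)^{-3}$. If $y$ violates a basic equation, it violates every constraint. Otherwise every vector $y_v$ has nonempty support. Moreover, on each edge $uv$, every label in the support of $y_v$ has a preimage in the support of $y_u$. If half of the edges had both supports smaller than $K$, then random labels from the supports would give value at least $1/(2K^2)>(\log N)^{-3}$. So the sampled vertex has support of size at least $K$ with probability at least $1/4$. By the Bonferroni inequality, $S$ meets such a support with probability at least $1/2$. Thus $\operatorname{unsat}\ge1/8$.

*Step 2: shorter blocks.* We give a faithful polynomial-time transformation from large block length $B$ to block length $(\log B)^{O(1)}$. It replaces $k$ by $3k+4$.

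Let $h$ be a power of $p$ with $\log_2B\le h<p\log_2B$. Let $r$ be least with $h^r>B$, so that $r\le h$. Put $q=h^3$, $D=2rh$ and $H=\mathbb F_h\subset\mathbb F_q$. Then $q/D\ge h/2$ is large and $q^r=B^{O(1)}$. Index the coordinates of a block by points of $H^r\setminus\{0\}$. Let $T\in GL_r(H)$ be multiplication by a generator of $\mathbb F_{h^r}^*$. It permutes $H^r\setminus\{0\}$ in a single cycle.

For a vector $a\in\mathbb F_p^B$, extend $a$ by zero to $H^r$, and let $\hat a$ be the interpolating polynomial with individual degrees less than $h$. For a scalar $b$, let $\hat b$ be obtained in this way from $(b,0,\dots,0)$.

Give each old block $v$ a table $f_v:\mathbb F_q^r\to\mathbb F_q$. Give each old equation $\sum_{i\le k}a_i\cdot x_{v_i}=b$ a table $(S,A_1,\dots,A_r):\mathbb F_q^r\to\mathbb F_q^{r+1}$. Accompany every table by a table of polynomials of degree at most $D$ on lines. The entries of all these tables, viewed as vectors over $\mathbb F_p$ and padded to a common length, are the new blocks.

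A new constraint samples an old equation and runs the line test on its $k+1$ tables. It then checks, at a uniform point $z\in\mathbb F_q^r$, that
$$\sum_i\hat a_i(z)f_{v_i}(z)-\hat b(z)=S(Tz)-S(z)+\sum_{j=1}^r(z_j^h-z_j)A_j(z).\tag{A.1}$$
All these conditions are affine over $\mathbb F_p$.

Given an old assignment, take $f_v=\hat x_v$. If an equation is satisfied, then the left side of (A.1) vanishes at $0$ and sums to zero over the cycle $H^r\setminus\{0\}$. So on $H^r$ it equals $S\circ T-S$, for some polynomial $S$ with individual degrees less than $h$. The difference vanishes on $H^r$ and has degree at most $D$. Dividing it by the polynomials $z_j^h-z_j$ gives $A_j$ of degree at most $D$ for which (A.1) holds identically. With the true restrictions as line tables, all tests for this equation pass. Hence $\operatorname{unsat}$ does not increase.

Conversely, given any tables, replace each point table by a nearest polynomial map of degree at most $D$. Fix an $\mathbb F_p$-linear projection of $\mathbb F_q$ onto $\mathbb F_p$. Decode $x_v$ by evaluating the polynomial of $v$ at the coordinate points and applying this projection.

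Consider an old equation that the decoded assignment violates. The polynomials cannot satisfy (A.1) identically, since summing over $H^r$ and projecting would give that equation. Both sides of (A.1) have degree at most $2D$, so they differ for at least half of the points $z$. Let $\delta$ be the probability that the new constraint fails, given this equation. Each of its tables is within $100\delta$ of its polynomial, and (A.1) reads $k+2$ entries, each uniformly distributed. Therefore
$$\delta\ge\tfrac12-100(k+2)\delta.$$
So $\delta\ge c/k$, and the transformation is faithful.

*Step 3: single variables.* Apply Step 2 twice. Now $B=(\log\log N)^{O(1)}$, so $p^B\le N$. Give each block a table $f_v:\mathbb F_p^B\to\mathbb F_p$, whose entries are the final variables. For a sampled equation, run the linearity test on its $k$ tables. Then check, with independent uniform $y_i$, that
$$\sum_i\big(f_{v_i}(y_i+a_i)-f_{v_i}(y_i)\big)=b.$$
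The tables $f_v(y)=x_v\cdot y$ pass whenever $x$ satisfies the equation. Conversely, decode each table to a nearest linear function. If the decoded assignment violates the equation, then the failure probability $\delta$ satisfies $\delta\ge1-2kC\delta$. So this step is also faithful.

Each final constraint involves at most $5k$ variables. Every sample space above has polynomial size and can be listed, so the reduction is deterministic. $\square$
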